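\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{The Girth Problem for Constructible Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

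\begin{abstract}
We show that the exponent in Erd\H{o}s's girth conjecture is attained by a constructible graph over an algebraically closed field only for $k=1,2,3,5$. More precisely, if $k=4$ or $k\geq 6$, a constructible graph $(V,E)$ with no cycle of length at most $2k$ satisfies $\dim E\leq(1+\frac1{k+1})\dim V$, in any characteristic. For $k=4$ it suffices to forbid cycles of length exactly $8$, and the resulting exponent $6/5$ is optimal. In particular, no fixed system of polynomial equations and inequations beats the generalized hexagons for the $8$-cycle problem over all large prime fields. We also obtain a Feit--Higman theorem for generalized polygons interpretable in algebraically closed fields.
\end{abstract}

\maketitle

\section{Introduction}

This paper settles the algebraic form of Erd\H{o}s's girth conjecture over algebraically closed fields of every characteristic:

\begin{mainthm}[Theorem \ref{main}] Let $G$ be a constructible graph over an algebraically closed field, and let $k=4$ or $k\geq 6$. If $G$ has no cycle of length at most $2k$, then
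$$\dim E(G)\leq\Big(1+\frac1{k+1}\Big)\dim V(G).$$
When $k=4$, the same holds as soon as $G$ has no cycle of length exactly $8$.
\end{mainthm}

A graph is \textit{constructible} if its vertex set $V(G)$ is a constructible subset of an affine space, and its edge set $E(G)$ is a symmetric, irreflexive, constructible subset of $V(G)^2$. The ratio $\dim E(G)/\dim V(G)$ plays the role of the exponent in a count of edges. Thus the theorem has the following consequence (Corollary \ref{finite fields}): if fixed polynomial equations and inequations over $\mathbb Z$ define a graph without $8$-cycles over every large prime field, then these graphs have $O(N^{6/5})$ edges, where $N$ is the number of vertices.

\subsection{The Girth Conjecture}

A graph on $N$ vertices with no cycle of length at most $2k$ has $O(N^{1+1/k})$ edges. By a theorem of Bondy and Simonovits \cite{BS}, it is enough to forbid the cycle of length $2k$. The following is usually attributed to \cite{Erd}.

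\begin{conjecture}[Erd\H{o}s's Girth Conjecture]\label{erdos} For each $k$ there are arbitrarily large graphs with $N$ vertices, at least $c_kN^{1+1/k}$ edges ($c_k>0$), and no cycle of length at most $2k$.
\end{conjecture}

The conjecture is trivial for $k=1$. For $k=2,3,5$ it is witnessed by the incidence graphs of projective planes, generalized quadrangles and generalized hexagons \cite{Ben}. To our knowledge all other cases are open, even if one forbids only the cycle of length $2k$. For $k=4$ the best known exponent is $6/5$, and comes from the hexagons. See \cite{FS} for a survey.

\subsection{The Algebraic Girth Problem}

The examples above are the rational points of the flag geometries of the groups of types $A_2$, $B_2$ and $G_2$. The same is true in spirit of Wenger's graphs \cite{Wen}, and of the graphs of Lazebnik, Ustimenko and Woldar \cite{LUW} for larger $k$: they come from polynomial equations which work over every field. It is natural to look for more examples of this kind. Shaska and Ustimenko \cite{SU} proved the dimension analog of the bound $N^{1+1/k}$, and raised the problem of constructing algebraic graphs of prescribed girth. Over algebraically closed fields, the question of sharpness reads:

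\begin{problem}[The Algebraic Girth Problem]\label{problem} For which $k$ is there an infinite constructible graph $G$ with no cycle of length at most $2k$ and with $\dim E(G)=(1+\frac1k)\dim V(G)$?
\end{problem}

By the Main Theorem, the answer is $k=1,2,3,5$. For $k=4$ we moreover get the exact exponent, since the hexagon of type $G_2$ has dimensions $5$ and $6$ and has no cycle of length less than $12$.

\subsection{Past Results}

Feit and Higman \cite{FH} showed that finite thick generalized $n$-gons exist only for $n=3,4,6,8$. Their proof rests on exact eigenvalue multiplicities. It does not apply to Problem \ref{problem}, where the count of vertices is extremal only to leading order.

Kramer and Tent \cite{KT} classified the algebraic generalized polygons in characteristic zero, using the theory of compact topological polygons. For complex projective manifolds with two $\mathbb P^1$-bundle structures, the three root systems were recovered by Mu\~noz, Occhetta and Sol\'a Conde \cite{MOS} and by Watanabe \cite{Wat}. All of these results concern complete geometries, while a graph as in Problem \ref{problem} comes with no compactification. Our method shows that a generalized $n$-gon interpretable in any algebraically closed field, with infinite point rows and line pencils, has $n\in\{3,4,6\}$ (Corollary \ref{polygons}). By contrast, Tent \cite{Tent} built generalized $n$-gons of finite Morley rank for all $n\geq3$.

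Obstructions to algebraic constructions are known for complete bipartite subgraphs, by work of Blagojevi\'c, Bukh and Karasev \cite{BBK}. For cycles, any obstruction must be rather delicate. Conlon \cite{Con} attains the exponent $1+1/k$ with boundedly many paths of length $k$ between any two vertices. Verstra\"ete and Williford \cite{VW} attain $5/4$, by explicit equations, with no three internally disjoint paths of length $4$ between two vertices. Our theorem says that `three' cannot be lowered to `two'.

\subsection{The Strategy: From Purity to Cycles}

The starting point is an idea from Castle's proof of the restricted trichotomy in characteristic zero \cite[Section 6]{Cas}. There one has a family of `curves' in a structure whose universe has unknown dimension. A curve always meets itself non-transversally. By purity of the ramification locus, this trivial degeneracy lies in a codimension one family of degeneracies, all occurring at generic points. But degeneracies can be detected combinatorially, and the sets which detect them have codimension at least the dimension of the universe. So that dimension is one.

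We apply the same reasoning to the map sending a walk of length $k$ to its endpoints. Say that each vertex has a $d$-dimensional set of neighbors. The map is trivially degenerate at walks which backtrack, and these have codimension $d$. The absence of short cycles says that there are no other degeneracies. For a graph as in Problem \ref{problem}, purity then forces $d=1$. As in \cite{Cas}, we look only at configurations whose edges are individually generic, so that constructible sets can be treated as smooth varieties. We borrow this strategy, but no theorem, from that paper.

Two things have to be added. First, purity concerns maps between varieties of equal dimension, and gives no gap below $1+1/k$. We instead study closed walks with \textit{two} independent degeneracies, using local cohomology in the manner of Hartshorne's connectedness argument \cite{Har}.

Second, we must rule out $d=1$. Here neighborhoods turn out to be rational curves, related by M\"obius transformations. We measure how these transformations degenerate when a walk backtracks. A $2\times2$ determinant identity, modeled on the identity of Fomin and Zelevinsky for generalized minors \cite{FZ}, gives a linear recurrence for the orders of vanishing. The recurrence forces $\cos(2\pi/(k+1))$ to be rational. A similar trigonometric conclusion appears in \cite{MOS}, by a different route.

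\subsection{Summary of the Paper}

Sections 2 and 3 fix conventions and introduce generic walks. Section 4 describes the closed walks near a doubly degenerate one. The Main Theorem is then a consequence of three results:
\begin{enumerate}
\item A counterexample has one-dimensional neighborhoods and $k$-dimensional vertex sets (Corollary \ref{curves}).
\item Such a graph gives rise to a \textit{generic $(k+1)$-gon} (Theorem \ref{polygon exists}).
\item Generic $n$-gons exist only for $n=3,4,6$ (Theorem \ref{346}).
\end{enumerate}
These occupy Sections 5, 6 and 7, and are combined in Section 8.

\subsection{About the Ground Field}

We do not decide Conjecture \ref{erdos} itself. Our hypothesis is that cycles are absent over an algebraically closed field. This is automatic for equations that work over all large prime fields, or over all extensions of one finite field. It does not cover constructions of unbounded degree, or those which depend on the arithmetic of particular fields, such as the choice of a non-square. We also leave open the optimal exponent for $k\geq6$, and the effect of forbidding only $2k$-cycles in that range.

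\section{Preliminaries}

\begin{convention} Throughout, $K$ is a countable algebraically closed field, and $\Omega$ is an algebraically closed extension of infinite transcendence degree. Varieties are reduced and defined over $K$, and tuples come from $\Omega$. We write $\dim(a/b)$ for the transcendence degree of $K(a,b)$ over $K(b)$. We write $\acl(b)$ and $\dcl(b)$ for the algebraic closure and the perfect closure of $K(b)$. Tuples $a,b$ are \textit{interalgebraic} if $\acl(a)=\acl(b)$. A \textit{copy} of $a$ over $b$ is the image of $a$ under an automorphism of $\Omega$ fixing $K(b)$. A \textit{specialization} of $a$ is a point of the locus of $a$ over $K$.
\end{convention}

We use the following standard properties without comment (see e.g. \cite{Mar}).

\begin{fact}\label{generic facts}\hfill
\begin{enumerate}
\item Given $a,b,c$, some copy of $a$ over $b$ is independent from $c$ over $b$.
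\item Suppose $a$ and $c$ are independent over $b$. Then $\acl(a,b)\cap\acl(b,c)=\acl(b)$. If $a'$ and $c'$ are copies of $a$ and $c$ over $\acl(b)$ which are also independent over $b$, then $(a',c')$ is a copy of $(a,c)$.
\item If $\bar a$ is a specialization of $a$, then $\dim\bar a\leq\dim a$, with equality only if $\bar a$ is a copy of $a$.
\item On a dense open subset of an irreducible variety, a constructible function becomes a morphism after composing with a power of Frobenius. (In characteristic zero, Frobenius means the identity.)
\item The quotient of a constructible set by a constructible equivalence relation is constructible.
\end{enumerate}
\end{fact}

We also need two facts from algebraic geometry. The first follows from Weil's extension theorem \cite[Theorem 3.1]{Mil}, by embedding the curve in its Jacobian.

\begin{fact}\label{weil} A rational map from a smooth variety to a smooth projective curve of positive genus is a morphism.
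\end{fact}

\begin{fact}[{\cite[Chapters 3 and 6]{BrS}}]\label{lc} Let $(R,\mathfrak m)$ be a Noetherian local ring of dimension $D$. For closed $X\subset\Spec R$, let $H^i_X$ denote the local cohomology of $R$ with support in $X$.
\begin{enumerate}
\item $H^D_{\{\mathfrak m\}}\neq0$.
\item If $X$ is the zero set of $s$ elements of $R$, then $H^i_X=0$ for $i>s$.
\item For closed $X$ and $Y$ there is a long exact sequence
$$\cdots\to H^i_X\oplus H^i_Y\to H^i_{X\cup Y}\to H^{i+1}_{X\cap Y}\to H^{i+1}_X\oplus H^{i+1}_Y\to\cdots.$$
\end{enumerate}
\end{fact}

\section{The Setting and Generic Walks}

\subsection{Incidences}

\begin{definition} An \textit{incidence} is a triple $(V_0,V_1,E)$ of smooth irreducible varieties, with $E$ locally closed in $V_0\times V_1$, such that each projection $E\to V_j$ is flat, of relative dimension $d_j\geq1$. Subscripts on $V$ and $d$ are read modulo 2.
\end{definition}

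Let $E$ be any irreducible subvariety of a product, of larger dimension than each of its two projections. By generic flatness, we obtain an incidence after passing to dense open subsets. We call this \textit{shrinking}.

Let $T$ be a finite tree with at least one edge, whose vertices are labeled $0$ and $1$ alternately. We write $\Hom(T)$ for the variety of maps which send vertices labeled $j$ into $V_j$, and edges into $E$.

\begin{lemma}\label{trees} Let $r$ be the codimension of $E$ in $V_0\times V_1$. Then $\Hom(T)$ has pure codimension $r\cdot|E(T)|$ in the corresponding product of the $V_j$. Each of its components dominates $E$ through each edge of $T$. If the non-empty fibers of both projections $E\to V_j$ are irreducible, then $\Hom(T)$ is irreducible.
\end{lemma}
\begin{proof} Build $T$ from any one edge by adding leaves. Adding a leaf at a vertex labeled $j$ is a base change of $E\to V_j$. So it gives a flat, hence open, map with fibers of pure dimension $d_j=\dim V_{j+1}-r$. This map is surjective, as the vertex already lies on an edge. All three statements follow by induction.
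\end{proof}

\begin{definition} A \textit{walk} of length $m$ and type $j$ is a sequence $(v_0,\dots,v_m)$ with $v_i\in V_{j+i}$, in which consecutive terms, suitably ordered, form a point of $E$. It is \textit{generic} if it is a generic point of a component of the variety of such walks. A \textit{generic edge} is a generic walk of length 1.
\end{definition}

Equivalently, a walk is generic if its edges are generic and $\dim(v_{i+1}/v_0,\dots,v_i)=d_{j+i}$ for each $i$. So the vertices of a generic walk are distinct, its reversal and subwalks are generic, and the two sides of any vertex are independent over that vertex. A walk which specializes to a generic walk is itself generic.

\subsection{The Setup}

\begin{assumption}\label{setup} Until the end of Section 6, we fix $k\geq4$, a constructible graph $G$ defined over $K$, and an incidence $(V_0,V_1,E)$ with $E\subset E(G)$. We assume one of the following:
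\begin{enumerate}
\item[(I)] $G$ has no cycle of length at most $2k$.
\item[(II)] $k=4$, and $G$ has no cycle of length $8$.
\end{enumerate}
\end{assumption}

We do not assume that $V_0$ and $V_1$ are disjoint. A \textit{path} in $G$ always has distinct vertices. In case (II), short cycles may exist, but they cannot move too freely:

\begin{lemma}\label{forbidden} Assume (II).
\begin{enumerate}
\item There is no walk $(a,b,c,f,a)$ with generic edges such that $c,f\notin\acl(a,b)$.
\item There is no path $(y_0,\dots,y_4)$ in $G$ such that $y_1,y_2,y_3\notin\acl(y_0,y_4)$.
\end{enumerate}
\end{lemma}
\begin{proof} (1) The pair $(c,f)$ is a copy of $(a,b)$. So there is a copy $(c,f,c_2,f_2)$ of $(a,b,c,f)$ which is independent from $(a,b)$ over $(c,f)$. Likewise there is a copy $(c_2,f_2,c_3,f_3)$ which is independent over $(c_2,f_2)$ from all earlier vertices. At each step, neither new vertex is algebraic over the earlier ones. So the eight vertices are distinct, and $a,b,c,f_2,c_3,f_3,c_2,f$ is an $8$-cycle.

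(2) The path and an independent copy of it over $(y_0,y_4)$ would form an $8$-cycle.
\end{proof}

\section{Detecting Degenerate Walks}

In this section we choose a closed walk of length $2k$ with two separate degeneracies, and show that all nearby closed walks are degenerate in the obvious ways.

\begin{notation} Put $\ell=k-3$. We present a closed walk of length $2k$ as four walks
$$(u_1,\dots,u_\ell),\quad(u'_1,\dots,u'_\ell),\quad(u_1,a,b,a',u'_1),\quad(u_\ell,c,f,c',u'_\ell),$$
where $u_i,u_i'\in V_i$. These closed walks form a subvariety $Z$ of $A=V_0^k\times V_1^k$. Fix a generic walk $(x_0,\dots,x_{\ell+1})$ of type 0, and let $\hat x\in Z$ be given by
$$u_i=u'_i=x_i,\qquad a=a'=x_0,\qquad b=x_1,\qquad c=c'=x_{\ell+1},\qquad f=x_\ell.$$
\end{notation}

\begin{proposition}\label{local} Every point of $Z$ which specializes to $\hat x$ satisfies:
\begin{enumerate}
\item $u_i=u'_i$ for all $i$.
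\item $a=a'$ or $b=u_1$.
\item $c=c'$ or $f=u_\ell$.
\end{enumerate}
\end{proposition}
\begin{proof} Say that a vertex of the walk \textit{lies over} the $x_i$ to which it specializes. The $x_i$ are distinct, so vertices lying over different $x_i$ are distinct.

Assume (I). Then the edges of the walk form a tree. The vertices $u_i$ and $u_i'$ cut the walk into two parts. One lies over $(x_0,\dots,x_i)$ and the other over $(x_i,\dots,x_{\ell+1})$, so they have no edge in common. But in a tree, every walk from $u_i$ to $u'_i$ contains all edges of the path between them. Hence $u_i=u'_i$. Now (2) and (3) hold because there are no $4$-cycles.

Assume (II), so that $\ell=1$. Write $u=u_1$ and $u'=u'_1$. All edges of the walk are generic, since they specialize to generic edges.

\begin{claim}\label{moves} Let $S$ be a walk made of vertices of our closed walk, and lying over a subwalk of $(x_0,x_1,x_2)$. Let $w$ be another vertex of the closed walk, not in $S$, which lies over the same point as some $w_0\in S$. Then $w\notin\acl(S)$.
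\end{claim}
\begin{proof} Both $S$ and its specialization are generic walks. If $w\in\acl(S)$, then specializing $(S,w)$ does not lower dimension, and so produces a copy of $(S,w)$. This is absurd, as $w$ and $w_0$ become equal.
\end{proof}

It follows that no $a^*\in\{a,a'\}$ and $c^*\in\{c,c'\}$ are joined by edges of the walk to two distinct vertices $w,w'$. Indeed, $(a^*,w,c^*)$ would be generic and $w'\notin\acl(a^*,w)$, contradicting Lemma \ref{forbidden}(1). Call this observation $(*)$.

Suppose $u\neq u'$. If $(u,a,b,a',u')$ is not a path, then $u$ and $u'$ have a common neighbor $a^*\in\{a,a'\}$. The same applies to $(u,c,f,c',u')$. There are three cases.
\begin{itemize}
\item Neither walk is a path. This contradicts $(*)$.
\item Exactly one is a path; by symmetry, say the second. Then $(a^*,u',c',f,c)$ is a path. By Claim \ref{moves} with $S=(a^*,u,c)$, none of $u',c',f$ lies in $\acl(a^*,c)$. This contradicts Lemma \ref{forbidden}(2).
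\item Both are paths. If $b\neq f$ they form an $8$-cycle. If $b=f$, then $a$ and $c$ are both joined to $u$ and $b$, contradicting $(*)$.
\end{itemize}
So $u=u'$. If (2) failed, Claim \ref{moves} would give $b,a'\notin\acl(u,a)$, and $(u,a,b,a',u)$ would contradict Lemma \ref{forbidden}(1). The proof of (3) is the same.
\end{proof}

\section{Reducing to Curves}

We now show that the components of $Z$ found above cannot meet in too small a set, because $Z$ is defined by few equations.

\begin{theorem}\label{inequality} We have $\dim E+d_1+\dots+d_{k-3}\geq k(d_0+d_1)-2$.
\end{theorem}
\begin{proof} For $\alpha,\beta\in\{0,1,2\}$, let $Z_{\alpha\beta}\subset Z$ be defined by $u_i=u'_i$ for all $i$, together with
\begin{itemize}
\item $a=a'$ if $\alpha=1$; $b=u_1$ if $\alpha=2$; and both if $\alpha=0$;
\item $c=c'$ if $\beta=1$; $f=u_\ell$ if $\beta=2$; and both if $\beta=0$.
\end{itemize}
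Each $Z_{\alpha\beta}$ has the form $\Hom(T)$ for a tree $T$. For $Z_{00}$ the tree is a path of length $k-2$, and each non-zero index adds one edge. In particular, $\dim Z_{00}$ is the left side of the desired inequality, and $\hat x$ is a generic point of a component of $Z_{00}$.

Let $R$ be the local ring of $A$ along this component, so that $D:=\dim R=\dim A-\dim Z_{00}$. We regard all our sets as closed subsets of $\Spec R$. Thus $Z_{00}$ is the closed point.

Since $E$ and the $V_j$ are smooth, $E$ is locally defined in $V_0\times V_1$ by $r$ equations, and the diagonal of $V_j^2$ by $\dim V_j$ equations. So by Lemma \ref{trees}, each $Z_{\alpha\beta}$ is defined by as many equations as its codimension in $A$. Each added edge lowers this codimension by at least one. Hence Fact \ref{lc}(2) gives
\begin{equation}\label{vanishing}
H^i_{Z_{\alpha\beta}}=0\quad\text{for }i>D-s,\text{ where $s$ of the indices $\alpha,\beta$ are non-zero.}
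\end{equation}

Put $Y_\alpha=Z_{\alpha1}\cup Z_{\alpha2}$. Note that $Z_{\alpha1}\cap Z_{\alpha2}=Z_{\alpha0}$ and $Y_1\cap Y_2=Y_0$. By Proposition \ref{local}, we have $Z=Y_1\cup Y_2$. We apply Fact \ref{lc}(3) three times, using \eqref{vanishing}.
\begin{itemize}
\item The sequence $H^{D-1}_{Y_0}\to H^D_{Z_{00}}\to H^D_{Z_{01}}\oplus H^D_{Z_{02}}=0$ shows that $H^{D-1}_{Y_0}\neq0$.
\item For $\alpha=1,2$, the sequence $0=H^{D-1}_{Z_{\alpha1}}\oplus H^{D-1}_{Z_{\alpha2}}\to H^{D-1}_{Y_\alpha}\to H^D_{Z_{\alpha0}}=0$ shows that $H^{D-1}_{Y_\alpha}=0$.
\item The sequence $H^{D-2}_Z\to H^{D-1}_{Y_0}\to H^{D-1}_{Y_1}\oplus H^{D-1}_{Y_2}=0$ shows that $H^{D-2}_Z\neq0$.
\end{itemize}
But $Z$ is the zero set of $2kr$ elements of $R$, so $D-2\leq2kr$. Since $r=\dim V_0+\dim V_1-\dim E$, we conclude that
$$\dim Z_{00}\geq\dim A-2kr-2=k(d_0+d_1)-2.\qedhere$$
\end{proof}

\begin{corollary}\label{curves} Let $N$ be an integer with $\dim V_0,\dim V_1\leq N$. If $\dim E>(1+\frac1{k+1})N$, then $d_0=d_1=1$ and $\dim V_0=\dim V_1=k$.
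\end{corollary}
\begin{proof} Put $d=\dim E-N$. Then $d_0,d_1\geq d\geq1$ and $N<(k+1)d$. By Theorem \ref{inequality}, $\dim E+2$ is at least a sum of $k+3$ terms equal to $d_0$ or $d_1$, with both occurring. Therefore
$$(k+2)d-2\leq N<(k+1)d,$$
so $d=1$ and $N=k$. Then $\dim E+2=k+3$, and each of the $k+3$ terms must be 1.
\end{proof}

\section{Producing a Generic Polygon}

\begin{definition}\label{generic polygon} Let $n\geq3$. A \textit{generic $n$-gon} is an incidence such that:
\begin{enumerate}
\item $\dim V_0=\dim V_1=n-1$ and $d_0=d_1=1$.
\item The non-empty fibers of both projections $E\to V_j$ are irreducible.
\item Two generic walks of length $n-1$, of the same type and with the same endpoints, are equal.
\end{enumerate}
\end{definition}

This notion is preserved by shrinking. Throughout this section we assume that our incidence has $d_0=d_1=1$ and $\dim V_0=\dim V_1=k$. In case (II) it need not satisfy (3), since two vertices may have the same neighbors. We will see that this is essentially all that can go wrong.

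\begin{lemma}\label{interalgebraic} Let $(v_0,\dots,v_m)$ and $(v'_0,\dots,v'_m)$ be generic walks of the same type with the same endpoints, where $m\leq k$. Then $v_i$ and $v'_i$ are interalgebraic for each $i$.
\end{lemma}
\begin{proof} In case (I) the walks are equal, since otherwise they contain a cycle of length at most $2k$. So assume (II). We use induction on $m$, the case $m=1$ being trivial.

Let $m=2$. Lemma \ref{forbidden}(1), applied to $(v_0,v_1,v_2,v'_1,v_0)$, gives $v'_1\in\acl(v_0,v_1)$. Symmetrically $v'_1\in\acl(v_1,v_2)$, so $v'_1\in\acl(v_1)$ by independence. Exchanging the walks gives the converse.

Let $m=3$ or $4$. For $i<m$, a generic walk of length $i$ is algebraic over its endpoints: apply the inductive hypothesis to an independent copy over the endpoints. Hence $\dim(v_i/v_0)=\dim(v'_i/v_0)=i$ for $i<m$. So if the walks share an interior vertex, it has the same position in both, and we are done by induction. Otherwise they form a cycle of length $2m$. For $m=4$ this is excluded by (II).

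It remains to exclude a $6$-cycle formed by generic walks $(a,b,c,f)$ and $(a,b',c',f)$.

\begin{claim}\label{hexagon} $c'\notin\acl(a,b,c)$, and $b'\in\acl(a,b,c)$.
\end{claim}
\begin{proof} Suppose $c'\in\acl(a,b,c)$. Then $f\notin\acl(c,c')$. Let $f_2$ be an independent copy of $f$ over $(c,c')$. The walks $(f,c,f_2)$ and $(f,c',f_2)$ are generic, so $c$ and $c'$ are interalgebraic by the case $m=2$. But then the path $(c,b,a,b',c')$ contradicts Lemma \ref{forbidden}(2). This proves the first statement. For the second, apply Lemma \ref{forbidden}(2) to the path $(c,f,c',b',a)$, noting that $f,c'\notin\acl(a,c)$.
\end{proof}

Exchanging the walks in Claim \ref{hexagon} gives $b\in\acl(a,b',c')$. If $b'\notin\acl(a,b)$, then comparing dimensions gives
$$\acl(a,b,c)=\acl(a,b,b')=\acl(a,b',c'),$$
contrary to the claim. So $b'\in\acl(a,b)$. Reversing both walks, we also get $c'\in\acl(c,f)$ and $b'\notin\acl(b,c,f)$. Thus $b'$ and $c'$ are adjacent and independent over $(b,c)$, and neither is algebraic over $(b,c)$. Take four copies of each over $\acl(b,c)$, with all eight independent. By Fact \ref{generic facts}(2) they span a complete bipartite graph, which contains an $8$-cycle.
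\end{proof}

\begin{theorem}\label{polygon exists} If $d_0=d_1=1$ and $\dim V_0=\dim V_1=k$, then a generic $(k+1)$-gon exists.
\end{theorem}
\begin{proof} From now on we forget $G$, and retain only the conclusion of Lemma \ref{interalgebraic}.

We first make the fibers irreducible. Let $(a_0,a_1)$ be a generic edge. Extend each $a_j$ to a tuple generating the algebraic closure of $K(a_j)$ in $K(a_0,a_1)$, and take the locus of the new pair. After shrinking, this is an incidence satisfying (1) and (2) of Definition \ref{generic polygon}. Its generic walks project to generic walks of the old incidence, and each vertex is interalgebraic with its projection. So Lemma \ref{interalgebraic} still holds, and we work with the new incidence.

For a generic vertex $v$, let $C_v$ be the closure of its set of neighbors. This is an irreducible curve. Call generic $v,v'\in V_j$ \textit{twins} if $C_v=C_{v'}$.

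Twins are interalgebraic. Indeed, if $w,w'$ are independent generic points of $C_v$ over $(v,v')$, then $(w,v,w')$ and $(w,v',w')$ are generic walks. Consequently:
\begin{itemize}
\item[($\dagger$)] Replacing an endpoint of a generic edge by a twin gives a generic edge.
\end{itemize}

By Fact \ref{generic facts}(5), there is a constructible map $v\mapsto\bar v$ on each $V_j$ which, on generic vertices, identifies exactly the twins. Each $\bar v$ is interalgebraic with $v$. Consider the incidence obtained by shrinking the locus of $(\bar v,\bar w)$, where $(v,w)$ is a generic edge. It satisfies (1) of Definition \ref{generic polygon}. The generic neighbors of $\bar v$ are the images of the generic points of $C_v$, so we can also arrange (2).

To check (3), take two generic walks of length $k$ in the quotient, of the same type and with the same endpoints. By ($\dagger$), they lift to generic walks $(v_i)$ and $(v'_i)$ with the same endpoints. So each $v_i$ is interalgebraic with $v_i'$. Suppose inductively that $v_{i-1}$ and $v'_{i-1}$ are twins. By ($\dagger$), $v_{i-1}$ is a generic point of both $C_{v_i}$ and $C_{v'_i}$ over $\acl(v_i)=\acl(v'_i)$. So these curves coincide, and $v_i$ and $v'_i$ are twins. Thus the two walks in the quotient are equal.
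\end{proof}

\section{On the Number of Sides of a Generic Polygon}

We now drop Assumption \ref{setup}.

\begin{assumption} Throughout this section, $n\geq3$ and $(V_0,V_1,E)$ is a generic $n$-gon.
\end{assumption}

By Lemma \ref{trees}, the walks of a given length and type form an irreducible variety. Put $M_j=V_j\times V_{j+n}$. Let $H_j\subset M_j$ be the closure of the set of pairs of endpoints of walks of length $n-2$ and type $j$. These depend only on the parity of $j$.

\subsection{Coordinates on Neighborhoods}

\begin{lemma}\label{basic}\hfill
\begin{enumerate}
\item A generic walk of length $n-1$ or $n-2$ lies in the $\dcl$ of its endpoints.
\item $H_j$ is an irreducible hypersurface in $M_j$.
\item Let $(v_0,\dots,v_n)$ be a generic walk. Then $(v_0,v_1)$ is independent from $v_n$, the pair $(v_{n-1},v_n)$ is independent from $v_0$, and
$$\dcl(v_0,v_1,v_n)=\dcl(v_0,v_{n-1},v_n).$$
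In particular $(v_0,v_n)$ is a generic pair.
\end{enumerate}
\end{lemma}
\begin{proof} For length $n-1$, (1) follows from Definition \ref{generic polygon}(3). Two generic walks of length $n-2$ with the same endpoints can be extended by a common generic edge, so the other case follows. Hence $\dim H_j=2n-3$, which gives (2). In (3), each of the two triples has the whole walk in its $\dcl$, and so has dimension $2n-1=\dim E+(n-1)$.
\end{proof}

\begin{lemma}\label{coordinates} After shrinking, there is for each $j$ a morphism $z_j:E\to\mathbb A^1$ such that the induced map $E\to V_j\times\mathbb A^1$ is injective.
\end{lemma}
\begin{proof} By Lemma \ref{basic}(3), there is a constructible bijection over $M_j$ between dense open subsets of $E\times V_{j+n}$ and $V_j\times E$. Restrict it to the fibers over a general $K$-point of $V_{j+n}$, and use Fact \ref{generic facts}(4). After shrinking, we get a smooth projective curve $C$ and a morphism $z:E\to C$ such that $E\to V_j\times C$ is injective. It suffices to show that $C$ is rational.

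Let $(v_0,\dots,v_{n-1})$ be a generic walk of type $j$. By Lemma \ref{basic}(1), after composing $z$ with a further power of Frobenius, we have
$$z(v_0,v_1)=g(v_0,v_{n-1})$$
for a rational map $g$ to $C$. If $C$ has positive genus, then $g$ is a morphism by Fact \ref{weil}. The displayed identity then holds for all walks, by irreducibility. Apply it to walks with $v_2=v_0$, letting $v_1$ vary and fixing the other vertices. We find that $z$ is constant on the edges through $v_0$, contradicting injectivity.
\end{proof}

For $v\in V_j$ and a neighbor $x$ of $v$, we write $z(v;x)$ for the value of $z_j$ on the edge joining them.

\subsection{A Bilinear Equation}

For each parity $j$, let $\mathcal O_j$ be the local ring of $M_j$ at the generic point of $H_j$. This is a discrete valuation ring. Fix a uniformizer $\Delta_j$.

For the rest of this subsection, fix $j$. Let $S\cong E\times E$ be the smooth variety of tuples $(x,v,u,y)$ such that $(v,u)\in M_j$, and $x$ and $y$ are neighbors of $v$ and $u$, respectively. It carries the functions $\xi=z(v;x)$ and $\eta=z(u;y)$.

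The map $S\to M_{j+1}$ given by $(x,y)$ is flat with irreducible fibers. So the preimage $\Gamma\subset S$ of $H_{j+1}$ is an irreducible hypersurface. Its generic points are the tuples $(v_1,v_0,v_n,v_{n-1})$ coming from generic walks of length $n$ and type $j$.

At such a point, $(v,u)$ is generic in $M_j$. Moreover, by Lemma \ref{basic}(3), $\xi$ and $\eta$ are transcendental over the perfect field $L=\dcl(v,u)$, and $L(\xi)$ and $L(\eta)$ have the same perfect closure. A one-variable function field over a perfect field has only its Frobenius roots as finite purely inseparable extensions. So $\eta$ is a M\"obius transform over $L$ of a Frobenius power, possibly negative, of $\xi$. Raising this relation to a Frobenius power, we see that $\Gamma$ satisfies an equation
$$F(\xi,\eta):=A_{11}\xi^q\eta^{q'}+A_{10}\xi^q+A_{01}\eta^{q'}+A_{00}=0.$$
Here $q,q'$ are powers of the characteristic (or are $1$), the coefficients lie in $K(M_j)$, and
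$$\det F:=A_{11}A_{00}-A_{10}A_{01}\neq0.$$
We scale $F$ so that its coefficients lie in $\mathcal O_j$, and at least one is a unit.

\begin{lemma}\label{compare} There are positive integers $\mu,\nu$ with the following property. Let $P$ be a scheme-theoretic point of $S$ at which $(v,u)$ is the generic point of $H_j$, and $(x,y)$ is the generic point of $H_{j+1}$ or of $M_{j+1}$. Then $F^\nu$ and $\Delta_{j+1}(x,y)^\mu$ generate the same ideal of $\mathcal O_{S,P}$.
\end{lemma}
\begin{proof} The function $F$ is regular on $S'=S\times_{M_j}\Spec\mathcal O_j$. We claim that its zero set there is $\Gamma\cap S'$.

Each of the two fibers of $S'\to\Spec\mathcal O_j$ is a geometrically irreducible surface, on which $(\xi,\eta)$ is injective. Since the reduction of $F$ is a non-zero polynomial, $F$ does not vanish identically on the special fiber. So every component of its zero set meets the generic fiber. There the zero set is the preimage of an irreducible plane curve under an injective morphism of surfaces. It is therefore irreducible, and it contains the generic point of $\Gamma$. This proves the claim.

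The function $\Delta_{j+1}(x,y)$ is regular at $P$, and its zero set in $\Spec\mathcal O_{S,P}$ is also given by $\Gamma$. As $\mathcal O_{S,P}$ is regular, we may take $\mu=\ord_\Gamma F$ and $\nu=\ord_\Gamma\Delta_{j+1}(x,y)$.
\end{proof}

\begin{notation} Put $m_j=\frac\nu\mu\ord_{H_j}(\det F)$. Making the above choices once for each parity, we obtain two rational numbers $m_0,m_1$.
\end{notation}

\subsection{The Recurrence}

Let $W$ be the variety of walks $(v_{-n},\dots,v_n)$ with $v_i\in V_i$. Let $B\subset W$ be the locus where $v_{-1}=v_1$. Both are irreducible by Lemma \ref{trees}. Choose a discrete valuation $\omega$ of $K(W)$ centered at the generic point of $B$. We regard the $v_i$ as the coordinates of the generic point of $W$, and define
$$w_j=\omega\big(\Delta_j(v_j,v_{j+n})\big)\qquad(-n\leq j\leq0).$$
These numbers are finite by Lemma \ref{basic}(3).

\begin{proposition}\label{recurrence} We have $w_{-n}=w_0=0$. For $-n<j<0$, we have $w_j>0$ and
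$$w_{j-1}+w_{j+1}=m_jw_j.$$
\end{proposition}
\begin{proof} Consider the subwalk $(v_j,\dots,v_{j+n})$ at the generic point of $B$. If $j=-n$ or $j=0$, it is a generic walk. So its endpoints are generic in $M_j$, and $w_j=0$. If $-n<j<0$, then deleting $v_0$ and identifying $v_{-1}$ with $v_1$ leaves a generic walk of length $n-2$. So its endpoints are generic in $H_j$, and $w_j>0$.

Now fix $j$ with $-n<j<0$, and let $F,\mu,\nu$ be the data for its parity, evaluated at $(v,u)=(v_j,v_{j+n})$. Put
$$\xi_\pm=z(v_j;v_{j\pm1}),\qquad\eta_\pm=z(v_{j+n};v_{j+n\pm1}).$$
Since $F$ is bilinear in $(\xi^q,1)$ and $(\eta^{q'},1)$, multiplicativity of determinants gives
$$F(\xi_-,\eta_-)F(\xi_+,\eta_+)-F(\xi_-,\eta_+)F(\xi_+,\eta_-)=\det F\cdot(\xi_--\xi_+)^q(\eta_--\eta_+)^{q'}.$$
We examine the terms.
\begin{itemize}
\item $F(\xi_+,\eta_-)=0$, because $v_{j+1}$ and $v_{j+n-1}$ are joined by a walk of length $n-2$.
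\item By the first paragraph, Lemma \ref{compare} applies to the image of the generic point of $B$ under each of the maps $(v_{j\pm1},v_j,v_{j+n},v_{j+n\pm1}):W\to S$. Hence $\omega(F(\xi_\pm,\eta_\pm))=\frac\mu\nu w_{j\pm1}$.
\item Neither $j$ nor $j+n$ is $0$. So at the generic point of $B$ we have $v_{j-1}\neq v_{j+1}$ and $v_{j+n-1}\neq v_{j+n+1}$. By Lemma \ref{coordinates}, both $\xi_--\xi_+$ and $\eta_--\eta_+$ have valuation $0$.
\item $\det F$ is a unit of $\mathcal O_j$ times a power of $\Delta_j$. Hence $\omega(\det F)=\ord_{H_j}(\det F)\cdot w_j$.
\end{itemize}
Applying $\omega$ to the identity now gives the recurrence.
\end{proof}

\begin{theorem}\label{346} If a generic $n$-gon exists, then $n\in\{3,4,6\}$.
\end{theorem}
\begin{proof} Since $n\geq3$, Proposition \ref{recurrence} shows that $m_0$ and $m_1$ are positive. Put $t_j=\sqrt{m_j}\,w_j$. Then $t_{-n}=t_0=0$, and for $-n<j<0$ we have $t_j>0$ and
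$$t_{j-1}+t_{j+1}=\sqrt{m_0m_1}\;t_j.$$
So $(t_j)$ is a positive eigenvector of the adjacency matrix of a path with $n-1$ vertices. Another positive eigenvector is $(\sin(|j|\pi/n))$, with eigenvalue $2\cos(\pi/n)$. The matrix is symmetric and the two vectors are not orthogonal, so the eigenvalues agree. Thus
$$4\cos^2(\pi/n)=m_0m_1\in\mathbb Q.$$
The left side is an algebraic integer in $[1,4)$, so it is $1$, $2$ or $3$. These values correspond to $n=3$, $4$ and $6$.
\end{proof}

\section{The Main Theorem and Its Consequences}

\begin{theorem}\label{main} Let $G$ be a constructible graph over an algebraically closed field, and let $k=4$ or $k\geq6$. Suppose that $G$ has no cycle of length at most $2k$, or that $k=4$ and $G$ has no cycle of length $8$. Then $\dim E(G)\leq(1+\frac1{k+1})\dim V(G)$.
\end{theorem}
\begin{proof} Dimensions, and the existence of cycles of a given length, are unchanged under extensions of algebraically closed fields. So we may assume that $G$ is defined over $K$ and take its points in $\Omega$.

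Suppose the inequality fails. Choose an irreducible locally closed $E\subset E(G)$ of maximal dimension. Then $\dim E>\dim V(G)$, so shrinking gives an incidence as in Assumption \ref{setup}. By Corollary \ref{curves} with $N=\dim V(G)$, and Theorem \ref{polygon exists}, there is a generic $(k+1)$-gon. This contradicts Theorem \ref{346}.
\end{proof}

We next return to finite graphs.

\begin{corollary}\label{finite fields} Let $k=4$ or $k\geq6$. Let $V\subset\mathbb A^s$ and $E\subset\mathbb A^{2s}$ be given by fixed Boolean combinations of polynomial equations. Assume one of the following:
\begin{enumerate}
\item The coefficients are integers, and $q$ ranges over all sufficiently large primes.
\item The coefficients lie in $\mathbb F_{q_0}$, and $q$ ranges over all powers of $q_0$.
\end{enumerate}
Suppose each $(V(\mathbb F_q),E(\mathbb F_q))$ is a graph with no cycle of length at most $2k$; if $k=4$, it suffices that none has a cycle of length $8$. Then
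$$|E(\mathbb F_q)|=O\big(|V(\mathbb F_q)|^{1+1/(k+1)}\big).$$
\end{corollary}
\begin{proof} We first check that the hypothesis on $(V,E)$ holds over $\overline{\mathbb Q}$ in case (1), and over $\overline{\mathbb F}_{q_0}$ in case (2). A failure is witnessed by finitely many points. In case (2) they lie in some $\mathbb F_q$. In case (1) they lie in a number field, in which infinitely many primes split completely. Reduction at all but finitely many of these primes preserves the relevant equations and inequations, and so gives a failure over $\mathbb F_q$.

Now suppose the bound fails along a sequence of $q$, and let $\Phi$ be a non-principal ultraproduct of these fields. Over $\overline\Phi$, let $V'$ and $E'$ be the closures of $V(\Phi)$ and $E(\Phi)$ in $V$ and $E$. Then $(V',E')$ is a constructible graph to which Theorem \ref{main} applies. The components of the Zariski closure of a set of $\Phi$-points are geometrically irreducible and defined over $\Phi$. So by the Lang--Weil estimates \cite{LW}, there is a constant $c$ such that, for almost all $q$ in the sense of the ultrafilter,
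$$|V(\mathbb F_q)|\geq\tfrac12q^{\dim V'}\quad\text{and}\quad|E(\mathbb F_q)|\leq cq^{\dim E'}.$$
Together with Theorem \ref{main}, this contradicts the choice of the sequence.
\end{proof}

Finally, recall that the incidence graph of a \textit{generalized $n$-gon} is bipartite, with diameter $n$ and girth $2n$.

\begin{corollary}\label{polygons} Suppose a generalized $n$-gon, with $n\geq3$ and with infinite point rows and line pencils, is interpretable in an algebraically closed field. Then $n\in\{3,4,6\}$.
\end{corollary}
\begin{proof} Suppose $n\geq5$, and put $k=n-1$. By Fact \ref{generic facts}(5), we may take the incidence graph to be constructible. It satisfies (I).

Projectivities give constructible bijections between the neighborhoods of any two vertices of the same kind, and of any two vertices at all if $n$ is odd \cite[Section 1.5]{VM}. So the neighborhoods have two dimensions $d_0,d_1\geq1$, which are equal if $n$ is odd. A component of maximal dimension of the set of flags then yields an incidence $(V_0,V_1,E)$ with these values of $d_0$ and $d_1$.

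Every flag is reached from a fixed one in at most $n$ steps, which alternately change the point and the line. Hence $\dim E\leq\frac n2(d_0+d_1)$. On the other hand, Theorem \ref{inequality} gives $\dim E\geq\frac{n+2}2(d_0+d_1)-2$. So $d_0=d_1=1$ and $\dim E=n$. Theorems \ref{polygon exists} and \ref{346} now give $n=6$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ben} C. T. Benson, \textit{Minimal regular graphs of girths eight and twelve}, Canad. J. Math. 18 (1966), 1091--1094.
\bibitem{BBK} P. Blagojevi\'c, B. Bukh and R. Karasev, \textit{Tur\'an numbers for $K_{s,t}$-free graphs: topological obstructions and algebraic constructions}, Israel J. Math. 197 (2013), 199--214.
\bibitem{BS} J. A. Bondy and M. Simonovits, \textit{Cycles of even length in graphs}, J. Combin. Theory Ser. B 16 (1974), 97--105.
\bibitem{BrS} M. Brodmann and R. Sharp, \textit{Local Cohomology}, 2nd ed., Cambridge University Press, 2013.
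\bibitem{Cas} B. Castle, \textit{Restricted trichotomy in characteristic zero}, J. Amer. Math. Soc. 37 (2024).
\bibitem{Con} D. Conlon, \textit{Graphs with few paths of prescribed length between any two vertices}, Bull. Lond. Math. Soc. 51 (2019), 1015--1021.
\bibitem{Erd} P. Erd\H{o}s, \textit{Extremal problems in graph theory}, in Theory of Graphs and its Applications (Smolenice, 1963), Prague, 1964, 29--36.
\bibitem{FH} W. Feit and G. Higman, \textit{The nonexistence of certain generalized polygons}, J. Algebra 1 (1964), 114--131.
\bibitem{FZ} S. Fomin and A. Zelevinsky, \textit{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. 12 (1999), 335--380.
\bibitem{FS} Z. F\"uredi and M. Simonovits, \textit{The history of degenerate (bipartite) extremal graph problems}, in Erd\H{o}s Centennial, Springer, 2013, 169--264.
\bibitem{Har} R. Hartshorne, \textit{Complete intersections and connectedness}, Amer. J. Math. 84 (1962), 497--508.
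\bibitem{KT} L. Kramer and K. Tent, \textit{Algebraic polygons}, J. Algebra 182 (1996), 435--447.
\bibitem{LW} S. Lang and A. Weil, \textit{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954), 819--827.
\bibitem{LUW} F. Lazebnik, V. Ustimenko and A. Woldar, \textit{A new series of dense graphs of high girth}, Bull. Amer. Math. Soc. 32 (1995), 73--79.
\bibitem{Mar} D. Marker, \textit{Model Theory: An Introduction}, Springer, 2002.
\bibitem{Mil} J. S. Milne, \textit{Abelian varieties}, in Arithmetic Geometry, Springer, 1986, 103--150.
\bibitem{MOS} R. Mu\~noz, G. Occhetta and L. Sol\'a Conde, \textit{A classification theorem on Fano bundles}, Ann. Inst. Fourier 64 (2014), 341--373.
\bibitem{SU} T. Shaska and V. Ustimenko, \textit{On the homogeneous algebraic graphs of large girth and their applications}, Linear Algebra Appl. 430 (2009), 1826--1837.
\bibitem{Tent} K. Tent, \textit{Very homogeneous generalized $n$-gons of finite Morley rank}, J. London Math. Soc. 62 (2000), 1--15.
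\bibitem{VM} H. Van Maldeghem, \textit{Generalized Polygons}, Birkh\"auser, 1998.
\bibitem{VW} J. Verstra\"ete and J. Williford, \textit{Graphs without theta subgraphs}, J. Combin. Theory Ser. B 134 (2019), 76--87.
\bibitem{Wat} K. Watanabe, \textit{$\mathbb P^1$-bundles admitting another smooth morphism of relative dimension one}, J. Algebra 414 (2014), 105--119.
\bibitem{Wen} R. Wenger, \textit{Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s}, J. Combin. Theory Ser. B 52 (1991), 113--116.
\end{thebibliography}

\end{document}
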